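\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\ta}{\widetilde{\alpha}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Out}{Out}

\title{Supersingular representations over local function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every connected reductive group over a local field of characteristic $p$ has an irreducible admissible supersingular representation over every field of characteristic $p$. With the theorem of Herzig--Kozio{\l}--Vign\'eras for $p$-adic fields, this settles the existence problem for all nonarchimedean local fields. For split, almost simple, simply connected groups, we also realize every simple supersingular Hecke module as the full space of pro-$p$ Iwahori invariants of an irreducible representation.
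\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a nonarchimedean local field of residue characteristic $p$. In 1994, Barthel and Livn\'e \cite{BL} sorted the irreducible mod $p$ representations of $\mathrm{GL}_2(F)$ with a central character into four classes. They described three of these and called the fourth supersingular. Breuil \cite{Br} determined the fourth class for $F=\mathbb{Q}_p$. For a general connected reductive group, Abe--Henniart--Herzig--Vign\'eras \cite{AHHV} classified the irreducible admissible representations in terms of the supersingular representations of Levi subgroups, and showed that supersingular is the same as supercuspidal.

The classification does not show that any admissible supersingular representation exists. Pa\v{s}k\=unas \cite{Pa} constructed such representations for $\mathrm{GL}_2(F)$ using the Bruhat--Tits tree. Herzig--Kozio{\l}--Vign\'eras \cite{HKV} then proved existence for all groups when $F$ has characteristic zero. For most groups their proof uses functions on the quotient by a cocompact lattice, and the fact that quotients of admissible representations are admissible. Neither is available when $F$ has characteristic $p$. Cocompact arithmetic lattices then exist only in type $A$ \cite{Ha75}, and admissibility does not pass to quotients. As far as we know, the existence problem in characteristic $p$ has remained open outside relative rank one and type $A$. Our main result solves it.

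\begin{thm}\label{thm:main}
Let $F$ be a local field of characteristic $p$, let $G$ be a connected reductive group over $F$, and let $C$ be a field of characteristic $p$. Then $G(F)$ has an irreducible admissible supersingular, or equivalently supercuspidal, representation over $C$.
\end{thm}

\begin{rmk}
\begin{enumerate}
\item There is no hypothesis on $p$ or on the residue field, and $G$ may be wildly ramified.
\item By \cite{HKV}, the conclusion now holds for every nonarchimedean local field of residue characteristic $p$.
\end{enumerate}
\end{rmk}

What characteristic $p$ offers in return is that $G(F)$ is a loop group. Write $F=\F_q(\!(t)\!)$, and let $H$ be split, almost simple and simply connected. A central extension of $H(F)$ by $\F_q^\times$ acts smoothly on the integrable modules of the affine Kac--Moody algebra of $H$, taken over $\F_q$. If $q-1$ divides the level, then $H(F)$ itself acts. Let $L(\Lambda)$ be the simple module of highest weight $\Lambda$, and let $I_1$ be the pro-$p$ Iwahori subgroup. Our second result makes the split case explicit.

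\begin{thm}\label{thm:split}
Let $\Lambda$ be a dominant affine weight whose level is a positive multiple of $q-1$, and suppose that $\langle\Lambda,\alpha_i^\vee\rangle\le q-1$ for every simple affine coroot $\alpha_i^\vee$.
\begin{enumerate}
\item $L(\Lambda)^{I_1}$ is the highest weight line. In particular, $L(\Lambda)$ is an admissible representation of $H(F)$ with absolutely irreducible socle $\pi(\Lambda)$.
\item $\pi(\Lambda)$ is supersingular provided that $\langle\Lambda,\alpha_i^\vee\rangle<q-1$ for some $i$.
\item Every simple supersingular module over the pro-$p$ Iwahori--Hecke algebra of $H(F)$ over $\overline{\F}_p$ is of the form $\pi(\Lambda)^{I_1}\otimes\overline{\F}_p$.
\end{enumerate}
\end{thm}

The proof uses the grading by loop rotation, which is not available for a wildly ramified group. For Theorem \ref{thm:main} we therefore embed $G$, after an unramified extension, in a split group $H$, and restrict a module $M$ of level $q-1$ to $G(F)$. We make no claim that this restriction is admissible. Instead, we show that no quotient of $M$ has an ordinary part (Theorem \ref{thm:nilp}). The reason is a count of degrees, similar to the proof of the Chevalley--Warning theorem. A translation raises the grading by a quadratic amount, and the sum over cosets in the corresponding Hecke operator lowers it by roughly twice as much or more.

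We then find an admissible quotient of $M$ by a global argument (Theorem \ref{thm:adm}). We spread $G$ out over $\F_q(t)$, split at infinity, and map $M$ to a space of automorphic functions by a matrix coefficient. Because the level is $q-1$, these functions satisfy a linear relation at infinity. The relation forces those of a fixed level to vanish far out in the cusps.

Several ingredients have classical models. The use of a lattice to obtain admissibility is taken from \cite{HKV}, and our finiteness argument follows Harder's for cusp forms \cite{Ha74}. The proof of Theorem \ref{thm:split} adapts Curtis's theorem on restricted weights \cite{Cu} and the passage from a finite unipotent group to a Frobenius kernel used by Lin--Nakano \cite{LN}. Modular representations of affine Kac--Moody algebras at the critical level were studied by Mathieu \cite{Ma96}.

The paper is arranged as follows. In \S\ref{sec:background}, we collect what we need about supersingular representations, loop groups and arithmetic groups. In \S\ref{sec:local}, we prove Theorem \ref{thm:split} and the vanishing of ordinary parts. Admissibility is proved in \S\ref{sec:adm}, the global models are constructed in \S\ref{sec:models}, and Theorem \ref{thm:main} is deduced in \S\ref{sec:general}.

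\subsection{Notation and Conventions}

From now on $F=\F_q(\!(t)\!)$ with $q=p^f$. We put $K=\F_q(t)$, $s=t^{-1}$ and $F_\infty=\F_q(\!(s)\!)$, so that $F$ and $F_\infty$ are the completions of $K$ at $0$ and $\infty$. We write $\A$ for the adeles of $K$ and $\Int(g)$ for conjugation by $g$. A group is \emph{basic} if it is absolutely almost simple, simply connected and isotropic.

Coefficient fields have characteristic $p$, and $\Ind$ denotes smooth induction. If $J$ is an open pro-$p$ subgroup, then a nonzero smooth representation has nonzero $J$-invariants, and it is admissible if and only if they are finite-dimensional. Every nonzero admissible representation has an irreducible subrepresentation: choose a nonzero subrepresentation whose $J$-invariants have minimal dimension, and take the span of the translates of these invariants.

\section{Background}\label{sec:background}

\subsection{Supersingular representations}

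Let $G$ be connected reductive over $F$. An irreducible admissible representation of $G(F)$ is \emph{supercuspidal} if it is not a subquotient of the parabolic induction of an irreducible admissible representation of a proper Levi subgroup. The following is proved in \cite{AHHV} for algebraically closed $C$ and in \cite{HV} in general.

\begin{thm}\label{thm:class}
An irreducible admissible representation $\pi$ of $G(F)$ over $C$ is supersingular if and only if it is supercuspidal. If it is not, then one of the following holds.
\begin{enumerate}
\item $\pi$ is a quotient of $\Ind_{Q(F)}^{G(F)}\tau$, for a parabolic subgroup $Q\ne G$ and an admissible representation $\tau$ of its Levi quotient.
\item The unipotent radical of a proper parabolic subgroup acts trivially on $\pi$.
\end{enumerate}
\end{thm}

In the notation of \cite{AHHV}, we have $\pi=I(P,\sigma,Q)$ with $P\neq G$, and the two cases are $Q\ne G$ and $Q=G$.

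For a cocharacter $\lambda$ of $G$ over $F$, let $N_\lambda$ be the unipotent subgroup on whose Lie algebra $\lambda$ has positive weights, and put $z=\lambda(t)$. Let $N_1\subset N_\lambda(F)$ be a compact open subgroup with $zN_1z^{-1}\subset N_1$. For a smooth representation $\Pi$, we have the operator
\[
U_\lambda:\Pi^{N_1}\to\Pi^{N_1},\qquad x\mapsto\sum_{u\in N_1/zN_1z^{-1}}uzx .
\]
Its $n$-th power is given by the same formula with $z^n$ in place of $z$.

\begin{defn}
For $G$ basic, $\Pi$ is \emph{nowhere ordinary} if for every $\lambda\ne0$ there is such a subgroup $N_1$ for which $U_\lambda$ is locally nilpotent.
\end{defn}

\subsection{Loop groups}\label{sec:loop}

Let $k$ be an algebraic extension of $\F_p$ and $E=k(\!(t)\!)$. Let $H$ be a pinned split, almost simple, simply connected group over $\F_p$, with maximal torus $T$, root homomorphisms $x_\alpha$, simple roots $\alpha_1,\dots,\alpha_l$ and highest root $\ta$. Normalize the Weyl-invariant form on $X_*(T)$ by $(\ta^\vee,\ta^\vee)=2$. For $m\ge1$, let $H_m$ be the kernel of $H(k[\![t]\!])\to H(k[t]/t^m)$.

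The real affine roots are the $\alpha+n\delta$, and $\alpha_0=\delta-\ta$. Let $\Lambda$ be a dominant integral affine weight of level $\ell>0$. In the irreducible integrable module of highest weight $\Lambda$ in characteristic zero, take the Chevalley lattice generated by a highest weight vector $v$, and let $V(\Lambda)$ be its base change to $k$. It carries the divided powers $e^{(j)}_{\alpha+n\delta}$ of the real root vectors. It is the sum of finite-dimensional weight spaces, with weights $\Lambda-\sum n_i\alpha_i$ where $n_i\geq0$. We call $n_0$ the \emph{energy} and $\sum n_i$ the \emph{height} of such a weight. The energy of a vector is the largest energy of a component.

Let $\widehat H(E)$ be the central extension of $H(E)$ by $k^\times$ obtained from the Steinberg group by means of the tame symbol, with its usual elements $\hat x_\alpha(y)$ \cite{Mt}. For finite $k$ it is a topological central extension. We normalize the symbol so that the exponent in the next theorem is $\ell$ and not $-\ell$.

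\begin{thm}[Garland {\cite[\S\S7, 12]{Ga}}]\label{thm:garland}
The group $\widehat H(E)$ acts on $V(\Lambda)$ in such a way that $a\in k^\times$ acts by $a^\ell$ and $\hat x_\alpha(\sum_n y_nt^n)$ acts by $\prod_n\sum_{j\ge0}y_n^j\,e_{\alpha+n\delta}^{(j)}$.
\end{thm}

Let $V=V(\Lambda_0)$ be the vacuum module, where $\langle\Lambda_0,\alpha_i^\vee\rangle$ is $1$ for $i=0$ and $0$ otherwise. It has level one, and its part of energy zero is $kv$. Let $v^*\in V^*$ be the coefficient of $v$.

\begin{lemma}\label{lem:V}
\begin{enumerate}
\item Every $g\in H_m$ has a lift $\hat g$ such that $\hat g-1$ lowers energy in $V(\Lambda)$ by at least $m$.
\item For $\mu\in X_*(T)$ and $x\in V$, a lift of $\mu(t)^n$ takes $x$ to a vector of energy at most $\frac12(\mu,\mu)n^2+O(n)$.
\item $H(k[s])$ fixes the line $kv^*$. There is $\xi\in V^*\smallsetminus kv^*$ such that
\[
x_{\ta}(as)\,\ta^\vee(s)\cdot kv^*=k(\xi+av^*)\qquad\text{for all }a\in k .
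\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The elements having such a lift form a group. This group is normalized by $H(k)$ and contains $x_\alpha(y)$ for $y\in t^mk[\![t]\!]$. It therefore contains $H_m$, by the Iwahori factorization and the identity
\begin{equation}\label{eq:sl2}
x_\alpha(1)\,x_{-\alpha}(y)\,x_\alpha(-1)=x_{-\alpha}\Big(\frac{y}{1+y}\Big)\,\alpha^\vee(1+y)\,x_\alpha\Big(\frac{-y}{1+y}\Big).
\end{equation}

(2) The lift permutes the weight spaces by the translation by $\pm n\mu$ in the affine Weyl group. Now apply \cite[(6.5.2)]{Ka}.

(3) Since $k[s]$ is Euclidean, $H(k[s])$ is generated by the $x_\alpha(as^n)$ with $n\geq0$, and their lifts $\hat x_\alpha(as^n)$ fix $v^*$. The weights of $V$ in $\Lambda_0+\Z\alpha_0$ are $\Lambda_0$ and $\Lambda_0-\alpha_0$. Their weight spaces span a direct summand for the group $\mathrm{SL}_2(k)$ attached to $\alpha_0$, and this summand is the standard representation. So $v^*$ also generates a standard representation. The elements $x_{\ta}(as)$ form the root group of this $\mathrm{SL}_2(k)$ that fixes $v^*$, and $\ta^\vee(s)$ differs from its Weyl element by an element of $H(k)$ on the right. The formula follows.
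\end{proof}

\begin{lemma}\label{lem:aut}
Suppose that $k$ is finite and $H$ is simply laced of rank at least two. Let $\varpi$ be a uniformizer of $E$ and $\mu\in X_*(T_\ad)$. Then $\Int(\mu(\varpi))$ lifts to an automorphism of $\widehat H(E)$ that is trivial on $k^\times$. On the preimage of $T(k)$, this automorphism is multiplication by a character $\chi_\mu:T(k)\to k^\times$. Every such character occurs for some $\mu$.
\end{lemma}

\begin{proof}
Put $m=\langle\alpha,\mu\rangle$. The rule $\hat x_\alpha(y)\mapsto\hat x_\alpha(\varpi^my)$ preserves the Steinberg relations. It sends the standard lift $\hat h_\alpha(a)$ of $\alpha^\vee(a)$ to
\[
\hat h_\alpha(a\varpi^m)\hat h_\alpha(\varpi^m)^{-1}=\{a,\varpi\}^{-m}\,\hat h_\alpha(a).
\]
The symbol is bimultiplicative, so the automorphism fixes all symbols and descends to $\widehat H(E)$. For $a\in k^\times$, the tame symbol $\{a,\varpi\}$ is $a^{\pm1}$. Finally, $T(k)=\prod_{i=1}^l\alpha_i^\vee(k^\times)$, and the integers $\langle\alpha_i,\mu\rangle$ are arbitrary.
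\end{proof}

\subsection{Arithmetic groups}

We use the following known results.

\begin{thm}\label{thm:arith}
\begin{enumerate}
\item \emph{(\cite{PR85,PR84})} If $G$ is basic over $F$, then $G(F)$ is perfect and its proper normal subgroups are central. The group of topological central extensions of $G(F)$ by $\mathbb{R}/\Z$ is killed by $q-1$.
\item \emph{(\cite{BT,Th})} Let $G'$ be semisimple and simply connected, with center $Z'$, over $L\in\{K,F,F_\infty\}$. The map $H^1(L,G'_\ad)\to H^2(L,Z')$ in flat cohomology is surjective, and it is injective for $L\neq K$.
\item \emph{(\cite[8.6]{BS})} Over $\overline{\F}_p(t)$, and over the maximal unramified extension of $F$, every connected reductive group is quasi-split and has trivial $H^1$.
\item \emph{(\cite{Pr})} Let $\bG$ be a group over $K$ with $\bG_F$ basic. Then $\bG(K)$ is dense in the adelic points of $\bG$ away from $0$.
\item \emph{(\cite{Ha69,Sp})} For such $\bG$, choose a maximal $K$-split torus $\mathbf S$ in a minimal parabolic $K$-subgroup. Let $A^+\subset\bG(F)\subset\bG(\A)$ consist of the $\lambda(t^{-1})$ with $\lambda\in X_*(\mathbf S)$ dominant. Then $\bG(\A)=\bG(K)A^+\Omega$ for a compact set $\Omega$.
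\end{enumerate}
\end{thm}

Part (5) is the existence of a Siegel set. Its compact factor $\omega$ in the parabolic subgroup has been absorbed into $\Omega$, using that $\bigcup_{a\in A^+}a^{-1}\omega a$ is relatively compact.

\section{Local results}\label{sec:local}

In this section, we study integrable modules as smooth representations. The two subsections are independent, and only the second is needed for Theorem \ref{thm:main}.

\subsection{Restricted weights}

Take $k=\F_q$, so that $E=F$. Let $L(\Lambda)$ be the quotient of $V(\Lambda)$ by the largest weight-graded subspace that is stable under all $e^{(j)}_{\pm\alpha_i}$ and does not contain $v$. This subspace is stable under the lifts of the simple reflections, hence under all $e^{(j)}_{\alpha+n\delta}$, hence under $\widehat H(F)$. When $q-1$ divides the level, Theorem \ref{thm:garland} and Lemma \ref{lem:V}(1) make $L(\Lambda)$ a smooth representation of $H(F)$.

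By the triangular decomposition, a weight vector killed by all $e^{(j)}_{\alpha_i}$ with $j\geq1$ generates a submodule with no weight above its own. In $L(\Lambda)$, such a vector is therefore a multiple of $v$.

\begin{proof}[Proof of Theorem \ref{thm:split}]
(1) Let $x\neq0$ be fixed by $I_1$. Write $x=x_0+\dots+x_d$, where $x_b$ has height $b$ and $x_d\ne0$. We must show that $d=0$.

Let $L_{\le d}$ be the part of $L(\Lambda)$ of height at most $d$. By Lemma \ref{lem:V}(1), $I_1$ acts on it through $I_1/H_{d+1}$. This is the group of $\F_q$-points of a unipotent algebraic group $\mathcal U$. The Iwahori factorization gives $\mathcal U=\operatorname{Spec}\F_q[y_1,\dots,y_N]$, where the $y_i$ are coefficients of power series and vanish at the identity.

Theorem \ref{thm:garland} over $\overline{\F}_p$ and \eqref{eq:sl2} show that $\mathcal U$ acts algebraically on $L_{\le d}$, by the lifts fixing $v$. Let $\mathbb{G}_m$ act on $\mathcal U$ by the combination of loop rotation and conjugation by $T_\ad$ that has weight one on every simple affine root group. The $y_i$ are homogeneous of positive degree. A matrix coefficient from height $b$ to height $b'$ is homogeneous of degree $b-b'$, as one checks on the root groups, which generate $\mathcal U$.

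If a polynomial vanishes on $\F_q^N$, then its homogeneous part of top degree lies in $(y_1^q,\dots,y_N^q)$. Indeed, replacing $y_i^q$ by $y_i$ lowers degrees, and monomials with all exponents less than $q$ are linearly independent functions. Apply this to the coordinates of $u\mapsto ux-x$. We find that $x_d$ is fixed by the subgroup scheme defined by $(y_1^q,\dots,y_N^q)$, which is the kernel of the $q$-power Frobenius. This subgroup is normal and $\mathbb{G}_m$-stable. Its space of invariants $W\subset L_{\le d}$ is therefore $\mathcal U$-stable and graded by height.

Suppose that $d>0$, and let $0\ne w\in W$ be homogeneous of least positive height $b$. For $0<j\neq b$ we have $e_{\alpha_i}^{(j)}w=0$, by minimality. If $b<q$, then $e^{(b)}_{\alpha_i}w=0$ because $w\in W$. If $b\geq q$, then $e^{(b)}_{\alpha_i}w=0$ because $\Lambda-b\alpha_i$ is not a weight. So all the $e^{(j)}_{\alpha_i}$ with $j\ge1$ kill every weight component of $w$. This gives $w=0$, a contradiction.

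Thus $L(\Lambda)^{I_1}=\F_qv$. After any extension of scalars, every nonzero subrepresentation contains $v$. So $v$ generates the socle, which is absolutely irreducible.

(2) and (3). Put $m_i=\langle\Lambda,\alpha_i^\vee\rangle$, and let $n_i$ be the standard lift of the $i$-th simple affine reflection. The vector $x_{\alpha_i}(a)n_iv$ is a polynomial in $a$ of degree $m_i$, with leading coefficient $(-1)^{m_i}v$. Hence the Hecke operator attached to $n_i$ acts by
\[
\sum_{a\in\F_q}x_{\alpha_i}(a)n_iv=\begin{cases}-v&\text{if }m_i=q-1,\\0&\text{if }m_i<q-1.\end{cases}
\]
The group $T(\F_q)$ acts on $v$ by the character $\chi$ with $\chi(\alpha_i^\vee(a))=a^{m_i}$ for $0\le i\le l$. Here $\alpha_0^\vee(a)$ means $\ta^\vee(a)^{-1}$.

Conversely, a character of the Hecke algebra is determined by a character $\chi$ of $T(\F_q)$ and the eigenvalues of these $l+1$ operators. By the quadratic relations, each eigenvalue is $0$ or $-1$, and it is $-1$ only if $\chi\circ\alpha_i^\vee$ is trivial. These data determine integers $m_i\in[0,q-1]$ as above. The resulting level $m_0+\langle\Lambda,\ta^\vee\rangle$ is divisible by $q-1$. The trivial character corresponds to $m_i=0$ for all $i$, and the sign character to $m_i=q-1$ for all $i$.

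Since $H$ is almost simple and simply connected, the simple supersingular modules are exactly the remaining characters \cite[Theorem 5.14]{Ol}. This proves (3). An irreducible admissible representation is supersingular if its $I_1$-invariants are \cite[Theorem 5.3]{OV}, \cite{HV}. This proves (2).
\end{proof}

\begin{rmk}
We do not determine whether $\pi(\Lambda)$ is all of $L(\Lambda)$.
\end{rmk}

\subsection{Representations of level $q-1$}\label{sec:level}

Let $G$ be basic over $F$, and let $k$ be a finite extension of $\F_q$. A closed immersion $j:G_E\to H_E$ has \emph{index one} if, over an algebraic closure, it takes the coroot of a long root to a conjugate of $\ta^\vee$.

Put $r=f(p-1)$. Let $d_1=0,d_2,\dots,d_r$ list each of $0,\dots,f-1$ exactly $p-1$ times, so that $\sum_ip^{d_i}=q-1$. Define
\[
M=V^{(d_1)}\otimes_k\dots\otimes_kV^{(d_r)},
\]
where $V^{(d)}$ is the base change of $V$ along $a\mapsto a^{p^d}$. We grade $M$ by the sum of the energies of the factors, \emph{without} weighting them by $p^{d_i}$.

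\begin{defn}
Let $j_1,\dots,j_r$ have index one. A linear action of $G(F)$ on $M$ is \emph{compatible} with $(j_i)$ if each $g$ acts by a scalar multiple of the tensor product of lifts of the $j_i(g)$.
\end{defn}

Given such an action, put $G_m=G(F)\cap\bigcap_ij_i^{-1}(H_m)$ for $m\geq1$. The lifts in Lemma \ref{lem:V}(1) are the ones fixing $v$, so they define an action of $G_1$. It differs from the given action by a character $G_1\to k^\times$. This character is trivial because $G_1$ is a pro-$p$ group. Hence
\begin{equation}\label{eq:lower}
g-1\text{ lowers energy in $M$ by at least $m$, for all }g\in G_m .
\end{equation}
In particular, $M$ is smooth.

\begin{thm}\label{thm:nilp}
For a compatible action, every quotient of $M$ is nowhere ordinary.
\end{thm}

\begin{proof}
Fix $\lambda\neq0$, and put $N=N_\lambda$ and $z=\lambda(t)$. Conjugating the $j_i$ by elements of $H(E)$ does not change the isomorphism class of $M$. So we may assume that every $j_i\lambda$ lies in $X_*(T)$. Put $N_m=N(F)\cap G_m$. Then $zN_1z^{-1}\subset N_1$, each $N_m$ is normal in $N_1$, and $N_m/N_{m+1}$ is elementary abelian. Let $B_n=z^nN_1z^{-n}$. It suffices to find sets $\Sigma_n$ of representatives for $N_1/B_n$ such that, for each $x\in M$,
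\begin{equation}\label{eq:goal}
\sum_{u\in\Sigma_n}uz^nx=0\qquad\text{for }n\gg0 .
\end{equation}

Let $a_1,\dots,a_D>0$ be the weights of $\lambda$ on $\mathfrak n=\operatorname{Lie}N$, and put $Q(\lambda)=\sum a_\nu^2$. Consider the cocharacters of a geometric maximal torus of $G$. On these, $Q(\lambda)=\frac12\sum_\alpha\langle\alpha,\lambda\rangle^2$ and $(j_i\lambda,j_i\lambda)$ are both Weyl-invariant quadratic forms, so they are proportional. On the coroot of a long root, the first is at least $4$ and the second equals $2$. Thus $(j_i\lambda,j_i\lambda)\le Q(\lambda)/2$. By Lemma \ref{lem:V}(2),
\begin{equation}\label{eq:up}
z^nx\text{ has energy at most }\tfrac r4\,Q(\lambda)\,n^2+O(n).
\end{equation}

We now choose $\Sigma_n$, using the chain of subgroups $N_mB_n$ from $N_1$ down to $B_n$. The coset space $N_mB_n/N_{m+1}B_n$ is a quotient of $N_m/N_{m+1}$, say of order $p^{c_m}$. Choose $g_{m,1},\dots,g_{m,c_m}\in N_m$ lifting a basis. The products $\prod_m\prod_\nu g_{m,\nu}^{b_{m,\nu}}$ with $0\le b_{m,\nu}<p$, ordered by increasing $m$, form a set of representatives $\Sigma_n$. In characteristic $p$,
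\[
\sum_{u\in\Sigma_n}u=\prod_m\prod_{\nu=1}^{c_m}(g_{m,\nu}-1)^{p-1}.
\]
By \eqref{eq:lower}, this operator lowers energy by at least
\begin{equation}\label{eq:down}
(p-1)\sum_{m\geq1}mc_m=(p-1)\sum_{m\ge1}\log_p[N_mB_n:B_n]=r\sum_{m\ge1}\log_q[N_m:N_m\cap B_n].
\end{equation}

It remains to estimate these indices. The coordinate ring of $N$ is positively graded by $\lambda$, and $N$ is smooth. So there is a $\lambda$-equivariant isomorphism of $F$-varieties $\mathfrak n\cong N$ taking $0$ to $1$. It matches Haar measures, because a nowhere vanishing top form on affine space is constant. Let $\mathcal L\subset\mathfrak n(F)$ be the lattice spanned by a basis of weight vectors. The coordinates of $j_i(u)$ centered at $1$ are polynomials without constant term in the linear coordinates of $u$. The converse also holds, since $j_i$ is a closed immersion. Hence there is a constant $c$ with
\[
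t^{m+c}\mathcal L\subset N_m\subset t^{m-c}\mathcal L\qquad\text{for all }m\geq1 .
\]
Comparing volumes gives
\[
\log_q[N_m:N_m\cap B_n]\ge\sum_\nu\max(0,na_\nu-m)-2cD .
\]
Summing over $m\le n\max_\nu a_\nu$ shows that \eqref{eq:down} is at least $\frac r2Q(\lambda)n^2-O(n)$. For large $n$ this exceeds the bound in \eqref{eq:up}. Since $M$ has no negative energies, \eqref{eq:goal} follows.
\end{proof}

\section{Main results}

In this section, we prove the following statement and then deduce Theorem \ref{thm:main} from it.

\begin{thm}\label{thm:basic}
Let $G$ be basic over $F$. Over some finite field, $G(F)$ has a nonzero admissible representation that is nowhere ordinary, has no nonzero invariant vector, and is trivial on the center of $G(F)$.
\end{thm}

Let $G_0$ be the split form of $G$, pinned over $\F_p$, with maximal torus $T_0$ and highest root $\beta$. For a finite extension $k$ of $\F_q$, put $E_\infty=k(\!(s)\!)$.

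\subsection{Admissibility}\label{sec:adm}

\subsubsection{Axiomatic setup}

\begin{defn}\label{defn:std}
A closed immersion $\iota:G_0\to H$ over $E_\infty$ is \emph{standard} if it maps $G_0(\F_q[\![s]\!])$ into $H(k[\![s]\!])$, and there are $h\in H(k[\![s]\!])$ and $c\in k[\![s]\!]^\times$ with
\[
\iota(\beta^\vee(y))=h\,\ta^\vee(y)\,h^{-1},\qquad\iota(x_\beta(y))=h\,x_{\ta}(cy)\,h^{-1}.
\]
\end{defn}

This property is preserved under conjugation by $H(k[\![s]\!])$ and by $T_\ad(k[\![s]\!])$. Throughout \S\ref{sec:adm}, we fix:
\begin{enumerate}
\item[(D1)] a group $\bG$ over $K$, with identifications $\bG_F=G$ and $\bG_{F_\infty}=(G_0)_{F_\infty}$;
\item[(D2)] closed immersions $\iota_1,\dots,\iota_r:\bG\to H$ over $k(t)$ that are standard over $E_\infty$, and hence have index one;
\item[(D3)] an action of $G(F)$ on $M$ compatible with $(\iota_i)$.
\end{enumerate}
Let $\Theta=\bigotimes_i(v^*)^{(d_i)}\in M^*$. For $x\in M$, define $\phi_x(g)=\langle\Theta,gx\rangle$. The space $\Pi=\{\phi_x\}$ of functions on $G(F)$, under right translation, is a quotient of $M$.

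\begin{thm}\label{thm:adm}
The representation $\Pi$ is admissible and has no nonzero $G(F)$-invariant vector.
\end{thm}

\subsubsection{The relation at infinity}

Define
\[
\Gamma=\{\gamma\in\bG(K):\iota_i(\gamma)\in H(k[t,s])\text{ for all }i\},\qquad\Gamma_0=\Gamma\cap G_0(\F_q[\![s]\!]).
\]
The group $\Gamma$ is cut out of $\bG(K)$ by a compact open subgroup of the adelic points away from $0$ and $\infty$. By Theorem \ref{thm:arith}(4), it is dense in $G_0(F_\infty)$. It acts on $M$ and $M^*$ through $G(F)$. Since $\iota_i(\Gamma_0)\subset H(k[s])$, Lemma \ref{lem:V}(3) shows that $\Gamma_0$ fixes the line $k\Theta$. Let $\Xi\subset M^*$ be the span of $G(F)\Theta$.

\begin{lemma}\label{lem:relation}
Let $\Delta\subset\Gamma$ be a subgroup whose closure in $G_0(F_\infty)$ contains $g\,x_\beta(F_\infty)\,g^{-1}$ for some $g\in G_0(\F_q[\![s]\!])$. Then $\Theta\in\sum_{\gamma\in\Delta}(\gamma-1)\Xi$.
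\end{lemma}

\begin{proof}
Since $H(k[t,s])$ is dense in $H(E_\infty)$, we have
\[
Y:=H(E_\infty)/H(k[\![s]\!])=H(k[t,s])/H(k[s]).
\]
By Lemma \ref{lem:V}(3), there is an $H(k[t,s])$-equivariant map from $Y$ to the set of lines in $V^*$ that sends the base point $y_0$ to $kv^*$.

Let $h_i$ and $c_i$ be the data of Definition \ref{defn:std} for the standard immersion $\iota_i\circ\Int(g)$. Write $\bar c_i\in k^\times$ for the residue of $c_i$. For $b\in k$, put
\[
y_{i,b}=h_i\,x_{\ta}(bs)\,\ta^\vee(s)\,y_0 .
\]
Approximate $h_i$ by an element of $H(k[s])$ and apply Lemma \ref{lem:V}(3). We obtain $\xi_i\in V^*\smallsetminus kv^*$ such that $y_{i,b}$ maps to the line $k(\xi_i+bv^*)$. Put $\Theta'=\bigotimes_i\xi_i^{(d_i)}$.

Through $\iota_i$, the element $g\beta^\vee(s)$ takes $y_0$ to $y_{i,0}$. A sufficiently close element of $\Gamma$ does the same for all $i$. Hence $\Theta'\in\Xi$.

Let $a\in\F_q$. Through $\iota_i$, the element $g\,x_\beta(-as)\,g^{-1}$ fixes $y_0$ and takes $y_{i,b}$ to $y_{i,b-\bar c_ia}$. Here we use that $x_{\ta}(s^2k[\![s]\!])$ fixes $\ta^\vee(s)y_0$. Choose $\gamma\in\Delta$ with the same effect on these finitely many points. A lift of $\iota_i(\gamma)$ then preserves the plane $\langle v^*,\xi_i\rangle$. Its effect on the lines of this plane shows that, up to a scalar, it fixes $v^*$ and sends $\xi_i$ to $\xi_i-\bar c_iav^*$.

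Put $\gamma_a=\gamma^{|k^\times|}$. Taking this power removes all scalars, and $|k^\times|\equiv-1\pmod p$. So
\[
\gamma_a\Theta'=\bigotimes_i(\xi_i+\bar c_ia\,v^*)^{(d_i)} .
\]
The right side is a polynomial in $a$ of degree $\sum p^{d_i}=q-1$, with leading coefficient $\epsilon\Theta$ for some $\epsilon\in k^\times$. Summing over $\F_q$ gives
\[
\sum_{a\in\F_q}(\gamma_a-1)\Theta'=-\epsilon\,\Theta. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:adm}]
Suppose that $\phi_x$ is right invariant under a subgroup $J\subset G(F)$. For $\xi\in\Xi$, the function $g\mapsto\langle\xi,gx\rangle$ is a linear combination of left translates of $\phi_x$, so it is also right $J$-invariant. Therefore
\begin{equation}\label{eq:vanish}
\langle(\gamma-1)\xi,\,gx\rangle=0\qquad\text{whenever }\xi\in\Xi\text{ and }g^{-1}\gamma g\in J .
\end{equation}
Taking $J=G(F)$, and $\Delta=\Gamma$ in Lemma \ref{lem:relation}, shows that $\Pi$ has no nonzero invariant vector.

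Now let $J$ be compact open. Apply Theorem \ref{thm:arith}(5) to elements of $G(F)\subset\bG(\A)$. The factor in $\bG(K)$ is then bounded away from the place $0$, so it lies in one of finitely many cosets of $\Gamma_0$. This gives
\[
G(F)=\Gamma_0\,R\,A^+\,\Omega_0
\]
with $R\subset\bG(K)$ finite and $\Omega_0\subset G(F)$ compact. Every function in $\Pi$ transforms on the left by a fixed character of $\Gamma_0$. So it suffices to show that, for each $\rho\in R$ and all but finitely many $a\in A^+$, every function in $\Pi^J$ vanishes on $\rho a\Omega_0$. There is nothing to prove if $\mathbf S$ is trivial.

Otherwise, let $\mathbf U$ be the root group of the highest root of $\mathbf S$. It is a vector group over $K$. Over $F_\infty$, it contains the highest root group of a Borel subgroup, and so does $\rho\mathbf U\rho^{-1}$. All Borel subgroups over $F_\infty$ are conjugate under $G_0(\F_q[\![s]\!])$. By strong approximation for vector groups, $\Delta=\Gamma\cap\rho\mathbf U(K)\rho^{-1}$ is dense in $\rho\mathbf U(F_\infty)\rho^{-1}$. Lemma \ref{lem:relation} thus gives a finite sum
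\[
\Theta=\sum_\nu(\rho u_\nu\rho^{-1}-1)\xi_\nu,\qquad u_\nu\in\mathbf U(K),\quad\xi_\nu\in\Xi .
\]
The relative root system is irreducible, so its highest root takes each value on only finitely many dominant cocharacters. Hence $a^{-1}u_\nu a\to1$ in $G(F)$ as $a$ leaves the finite subsets of $A^+$. For all but finitely many $a$, we conclude that $\omega^{-1}a^{-1}u_\nu a\omega\in J$ for every $\nu$ and every $\omega\in\Omega_0$. By \eqref{eq:vanish}, every $\phi_x\in\Pi^J$ then vanishes on $\rho a\Omega_0$.
\end{proof}

\subsection{Global models}\label{sec:models}

We now construct data (D1)--(D3) for an arbitrary basic group $G$.

\begin{lemma}\label{lem:model}
There is a group $\bG$ over $K$ with $\bG_F\cong G$ that is split over $F_\infty$. If $G$ is an inner form of $G_0$, then $\bG$ can be taken to be one too.
\end{lemma}

\begin{proof}
The group $\Out(G_0)$ is a symmetric group on at most three letters. So the outer class of $G$ is given by an \'etale $F$-algebra, and hence by a separable polynomial. By Krasner's lemma and weak approximation, this algebra comes from an \'etale $K$-algebra that splits over $F_\infty$. In the inner case we take the split algebra. Let $\bG^*$ be the corresponding quasi-split group, with center $\mathbf Z$.

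Let $X$ be the Cartier dual of $\mathbf Z$. By Poitou--Tate duality \cite{Ce}, the sequence
\[
H^2(K,\mathbf Z)\to\bigoplus_wH^2(K_w,\mathbf Z)\to X(K)^\vee
\]
is exact, where $\vee$ denotes the Pontryagin dual. Each summand $H^2(K_w,\mathbf Z)=X(K_w)^\vee$ surjects onto $X(K)^\vee$. Using a third place, we see that $H^2(K,\mathbf Z)$ surjects onto $H^2(F,\mathbf Z)\times H^2(F_\infty,\mathbf Z)$. By Theorem \ref{thm:arith}(2), some inner twist of $\bG^*$ has the class of $G$ over $F$ and is trivial over $F_\infty$.
\end{proof}

\begin{lemma}\label{lem:split}
There are a simply laced $H$ of rank at least two and a closed immersion $\iota_0:G_0\to H$ over $\F_p$ with the following properties.
\begin{enumerate}
\item $\iota_0(T_0)\subset T$, and $\iota_0$ maps the $\mathrm{SL}_2$ of the root $\beta$ onto the $\mathrm{SL}_2$ of a root of $H$.
\item Some subgroup $\Phi\subset H_\ad(\F_p)$ normalizes $G_0$ and maps isomorphically to $\Out(G_0)$.
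\end{enumerate}
\end{lemma}

\begin{proof}
If $G_0$ is not simply laced, realize it as the fixed group of a pinned automorphism:
\[
B_n\subset D_{n+1},\qquad C_n\subset A_{2n-1},\qquad F_4\subset E_6,\qquad G_2\subset D_4 .
\]
Its long roots correspond to the fixed roots, and $\Phi=1$.

In types $A_{n-1}$ and $E_n$, realize $G_0$ as the derived group of a standard Levi subgroup in type $D_{2n}$ and $E_8$, respectively. The Weyl group of $H$ contains $-1$, so the Chevalley involution lies in $H_\ad(\F_p)$. When $\Out(G_0)\neq1$, let it generate $\Phi$.

In type $D_n$ with $n\geq5$, use $\mathrm{Spin}_{2n}\subset\mathrm{Spin}_{2n+2}$. Let $\Phi$ be generated by the element of $\mathrm{SO}_{2n+2}$ that exchanges the two basis vectors in each of the last two hyperbolic planes.

In type $D_4$, use $\mathrm{Spin}_8\subset F_4\subset E_6$, where $\mathrm{Spin}_8$ is generated by the long root groups of $F_4$. The short simple roots of $F_4$ give a subgroup $\mathrm{SL}_3$ whose Weyl group induces all symmetries of the $D_4$ diagram. Let $\Phi\subset\mathrm{SL}_3(\F_p)$ consist of the permutation matrices multiplied by their signs.
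\end{proof}

Let $Z$ be the center of $G(F)$. It is finite of order prime to $p$.

\begin{lemma}\label{lem:iota}
There are a finite extension $k/\F_q$, identifications as in \emph{(D1)}, a closed immersion $\iota:\bG\to H$ over $k(t)$, and elements $h_0\in H(E)$ and $h_\infty\in H(E_\infty)$ such that $\Int(h_\infty^{-1})\circ\iota$ is standard and $h_0^{-1}\iota(Z)h_0\subset T(k)$.
\end{lemma}

\begin{proof}
Take $\bG$ from Lemma \ref{lem:model}, and twist $\iota_0$ by the outer class $\operatorname{Gal}(K^{\mathrm{sep}}/K)\to\Phi$ of $\bG$. This embeds an inner form of $\bG$ in an inner form of $H$. By Theorem \ref{thm:arith}(3), these groups become isomorphic to $\bG$ and $H$ over $k(t)$ for some finite $k$. We obtain $\iota$. If the outer class is trivial, we use the identity map of $H$.

The outer class is trivial at $\infty$. So over $E_\infty$ we have $\iota=b\circ\iota_0\circ a$, for automorphisms $a$ of $G_0$ and $b$ of $H$. An automorphism of a split simply connected group over $E_\infty$ is the product of conjugation by a point of the group, conjugation by a point of the adjoint torus, and a pinned automorphism. A point of the torus is in turn the product of an integral point and a cocharacter evaluated at $s$. We may therefore write
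\[
a=\Int(g)\Int(\tau_0)\,a_0,\qquad b=b_0\Int(\tau)\Int(h).
\]
Here $a_0$ and $b_0$ are defined over $K$, the points $\tau_0$ and $\tau$ of the adjoint tori are integral, $g\in G_0(E_\infty)$ and $h\in H(E_\infty)$. If $b$ is the identity, we take $b_0$ to be the identity.

Replace $\iota$ by $b_0^{-1}\circ\iota$, and change the identification at $\infty$ by $a_0$. Then $\iota$ is $H(E_\infty)$-conjugate to $\Int(\tau)\circ\iota_0\circ\Int(\tau_0)$, which is standard by Lemma \ref{lem:split}(1).

It remains to find $h_0$. If $G$ is an inner form of $G_0$, then $\iota(Z)$ is a finite subgroup of $T(E)$, hence of $T(k)$, and we take $h_0=1$. Otherwise $Z$ is cyclic, because in type $D_{2m}$ a nontrivial diagram automorphism has cyclic fixed group on the center. The image of a generator of $Z$ is geometrically conjugate to an element of $T(\overline{\F}_p)$. The centralizer of this element is connected and reductive, since $H$ is simply connected \cite[Theorem 8.1]{St}. By Theorem \ref{thm:arith}(3), the two elements are conjugate over a finite unramified extension of $F$. We enlarge $k$ accordingly.
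\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:basic}]
The element $\varpi=t/(1-t)$ is a uniformizer at $0$ and a unit at $\infty$. By Lemma \ref{lem:aut}, there is a finite set $\mathcal X\subset X_*(T_\ad)$ containing $0$ such that the $\chi_\mu$ with $\mu\in\mathcal X$ exhaust the characters $T(k)\to k^\times$.

By weak approximation, we may conjugate the immersion $\iota$ of Lemma \ref{lem:iota} by an element of $H(k(t))$ so that $h_0$ and $h_\infty$ become as close to $1$ as we wish. In particular, we may assume that $\iota$ is standard and that $\Int(\mu(\varpi))(h_0)\in H_1$ for all $\mu\in\mathcal X$. For some $\mu\in\mathcal X$ to be chosen below, put
\[
\iota_1=\Int(\mu(\varpi))\circ\iota,\qquad\iota_2=\dots=\iota_r=\iota .
\]
These immersions are standard, so we have (D1) and (D2).

Let $\widehat G$ be the pullback of $\widehat H(E)$ to $G(F)$ along $\iota$. It acts on each factor of $M$, where on the first factor we compose with the automorphism of Lemma \ref{lem:aut}. An element $a\in k^\times$ acts on $M$ by $a^{q-1}$. By Theorem \ref{thm:arith}(1), this character of $k^\times$ extends to a character $\psi$ of $\widehat G$, after embedding $k^\times$ in $\mathbb{R}/\Z$. The values of $\psi$ lie in $k^\times$ because $G(F)$ is perfect. Twisting by $\psi^{-1}$ gives a compatible action of $G(F)$, which is (D3).

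Let $x=\bigotimes_iv^{(d_i)}$. We have $\iota(Z)\subset h_0T(k)h_0^{-1}$, and both $H_1$ and $T(k)$ fix the line $kv$. So $x$ is an eigenvector for $Z$. Since $d_1=0$, its character is the product of $\zeta\mapsto\chi_\mu(h_0^{-1}\iota(\zeta)h_0)$ and a character $Z\to k^\times$ that does not depend on $\mu$. Every $k^\times$-valued character of a subgroup of $T(k)$ extends to $T(k)$. We can therefore choose $\mu$ so that $Z$ fixes $x$.

Now $\phi_x(1)=1$, so the subrepresentation $\Pi^Z$ of $\Pi$ is nonzero. It has the required properties by Theorems \ref{thm:nilp} and \ref{thm:adm}.
\end{proof}

\subsection{General reductive groups}\label{sec:general}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\widetilde G$ be the product of the isotropic $F$-simple factors of the simply connected cover of the derived group of $G$. Write $\widetilde G=\prod_i\operatorname{Res}_{F_i/F}G_i$, where $G_i$ is basic over a finite separable extension $F_i$ of $F$. Apply Theorem \ref{thm:basic} to each $G_i$, restrict scalars to $\F_p$, and extend them to $C$. This gives representations $\Pi_i$ over $C$ with the same properties. Their tensor product $\Pi^+$ is an admissible representation of $\widetilde G(F)$ that is trivial on the center.

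Let $A$ be the maximal split central torus of $G$, and put $\Lambda_A=\{\mu(t):\mu\in X_*(A)\}$. The morphism $\widetilde G\times A\to G$ is finite. So $\widetilde G(F)\times\Lambda_A$ has closed image $G'$ in $G(F)$, and the kernel is a finite central subgroup of $\widetilde G(F)$.

The subgroup $G'$ is normal, and it is also cocompact. To see this, let $S$ be a maximal split torus of $G$, with centralizer $Z_G(S)$. The Bruhat decomposition gives $G(F)=G'\,Z_G(S)(F)$. The quotient $Z_G(S)(F)/S(F)$ is compact, and $G'$ contains $\mu(t)$ for all $\mu$ in a subgroup of finite index in $X_*(S)$.

Regard $\Pi^+$ as a representation of $G'$ that is trivial on $\Lambda_A$. Then $\Ind_{G'}^{G(F)}\Pi^+$ is nonzero and admissible. Let $\pi$ be an irreducible subrepresentation. Evaluation at $1$ gives a nonzero $G'$-equivariant map $\mathrm{ev}:\pi\to\Pi^+$. We exclude the two cases of Theorem \ref{thm:class}.

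In case (2), some $G_i(F)$ acts trivially on $\pi$, by Theorem \ref{thm:arith}(1). This is impossible, because $\Pi_i$ has no nonzero invariant vector.

In case (1), we obtain a nonzero $G'$-equivariant map $\mathrm{ev}':\Ind_{Q(F)}^{G(F)}\tau\to\Pi^+$. There are cocharacters $\lambda_i$ of $G_i$, not all zero, such that the unipotent radical of a parabolic opposite to $Q$ has $F$-points $N=\prod_iN_{\lambda_i}(F_i)$. Let $z\in G'$ be the image of $(\lambda_i(t_i))_i$, where $t_i$ is the chosen uniformizer of $F_i$. It is central in the common Levi subgroup of the two parabolics. Since the $\Pi_i$ are nowhere ordinary, there is a compact open subgroup $N_1\subset N$ for which
\[
U=\sum_{u\in N_1/zN_1z^{-1}}uz
\]
is locally nilpotent on $(\Pi^+)^{N_1}$.

For $w\in\tau$, let $\varphi_w\in\Ind_{Q(F)}^{G(F)}\tau$ be the function supported on $Q(F)N_1$ with value $w$ on $N_1$. Then $U\varphi_w=\varphi_{zw}$. As $\tau$ is admissible, $w$ lies in a finite-dimensional subspace on which $z$ acts bijectively. Local nilpotence of $U$ therefore forces $\mathrm{ev}'(\varphi_w)=0$.

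The translates $uz^n\varphi_w$ with $u\in N$ span the functions supported on the open cell $Q(F)N$, and the $G'$-translates of this cell cover $G(F)$. So the $\varphi_w$ generate the induced representation under $G'$. Hence $\mathrm{ev}'=0$, a contradiction.

Thus $\pi$ is supersingular.
\end{proof}

\end{document}
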